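\documentclass[a4paper, 10pt, reqno]{article}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{lemma}{section}

\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\CokJ}{\mathrm{Cok}\,J}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\fr}{\mathrm{fr}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Th}{Th}

\title{Zoll metrics and the smooth structure\\ of complex projective space}
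\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Bott and Samelson showed that a manifold whose geodesics are all simple closed curves of the same length has the cohomology ring of a compact rank one symmetric space. In 1978 Besse asked whether it must be diffeomorphic to that space. We prove that it must when the space is $\CP^n$ with $n\geqslant 3$. The result holds for Finsler metrics, and the geodesics need not be simple. The proof combines a finite dimensional approximation of the path space with several general results. These include a linearisation theorem for families of functions of index at most one, and a method for detecting the cokernel of $J$ by traces of cyclic permutations.
\end{abstract}

\section{Introduction}

\subsection{Background and results}

Let $M$ be a closed connected smooth manifold. A Riemannian or Finsler metric on $M$ is called \emph{Zoll} if all of its unit speed geodesics are periodic with the same least period. The standard examples are the compact rank one symmetric spaces, that is, the spheres and the real, complex, quaternionic and octonionic projective spaces. The basic restriction on other examples is the following.

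\begin{theorem*}[Bott \cite{Bott}, Samelson \cite{Samelson}; see {\cite[7.23]{Besse}}]
Suppose that $M$ has a Zoll Riemannian metric whose closed geodesics are simple. Then $M$ has the integral cohomology ring of a compact rank one symmetric space. If that space is $\CP^n$, then $M$ is homotopy equivalent to $\CP^n$.
\end{theorem*}

This leaves a great deal of room. For each $n\geqslant 3$ there are infinitely many smooth manifolds homotopy equivalent to $\CP^n$ \cite{Hsiang,MY}, and for each $n\geqslant 4$ there are manifolds homeomorphic but not diffeomorphic to it \cite{HKX}. Besse \cite[Question 7.72]{Besse} asked whether a manifold as in the theorem is always \emph{diffeomorphic} to a symmetric space. The question was recently raised again by Cieliebak, Oancea and Shelukhin \cite[\S3.1]{COS}. We answer it for complex projective spaces, outside real dimension four.

\begin{TheoremA}
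Let $M$ be a closed simply connected manifold of dimension $m\geqslant 5$ with $\pi_2(M)\neq 0$. If $M$ admits a Zoll Finsler metric, then $m=2n$ and $M$ is diffeomorphic to $\CP^n$.
\end{TheoremA}

The metric is not assumed to be reversible, and its geodesics may cross themselves. Such metrics on $\CP^n$ are plentiful: one can compose the Fubini--Study norm on $T^\ast\CP^n\setminus 0$ with any homogeneous symplectomorphism close to the identity. So the conclusion cannot be strengthened to an isometry. The two theorems above have the following consequence.

\begin{corollary*}
Let $n\geqslant 3$. Besse's question has a positive answer for manifolds with the cohomology ring of $\CP^n$. Among the closed smooth manifolds homotopy equivalent to $\CP^n$, only $\CP^n$ itself admits a Zoll metric.
\end{corollary*}

\subsection{Relationship with previous results}

The diffeomorphism type was previously known under additional geometric hypotheses. A \emph{Blaschke manifold}, meaning one whose injectivity radius equals its diameter, is Zoll. Work of Yang and McKay shows that a Blaschke manifold with the cohomology of $\CP^n$ is diffeomorphic to $\CP^n$; see \cite{McKay}. A recent preprint proves that every Blaschke manifold is symmetric \cite{Blaschke}. Li and Song \cite{LiSong} proved that a Zoll manifold of type $\CP^n$ with an entire Grauert tube is isometric to $\CP^n$, up to scale.

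The approach of Yang and McKay rests on a fibration of the unit tangent spheres by great circles, which comes from the cut locus. A general Zoll metric provides no such fibration. We will find a family of circles in the path space instead. These circles have no linearity property, and homotopy theory will have to make up for its absence.

\subsection{Relationship with string topology and $K$-theory}

Hepworth \cite{Hepworth} computed the string topology of $\CP^n$ by means of a finite dimensional space of loops, made from the circles that lie in projective lines. This reduced his problem to one about circle actions on the tangent sphere bundle and characteristic classes. The resulting algebra is a homotopy invariant \cite{CKS}, so it cannot settle Besse's question. We follow the same route, from loops to sphere bundles, but we retain the smooth structure of the finite dimensional model and not only its homology.

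The information so retained belongs to Waldhausen's $K$-theory. Our Theorem~\ref{SphereTheorem} is in the spirit of an injectivity statement for the Hatcher--Waldhausen map from $G/O$ to the stable $h$-cobordism space of a point \cite{Waldhausen}. B\"okstedt \cite{Bokstedt} proved that this map is a rational equivalence, and Rognes \cite[Remark 3.7]{Rognes} suggested that at odd regular primes it identifies the cokernel of $J$ with a factor of the target. We will not use $h$-cobordism spaces, but the invariant of \S\ref{TraceSection} is modelled on the cyclotomic trace \cite{BHM}.

\subsection{Outline of the paper}

We first prove three general results, none of which involves a Zoll metric.
\begin{enumerate}
\item \emph{Simple equivalences of bundles.} In \S\ref{SimpleSection} we call a map of smooth bundles \emph{simple} if it becomes a diffeomorphism after thickening. We use negative curvature to show that a family of functions of index at most one gives a simple equivalence to a bundle of points or circles.
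\item \emph{Cyclic permutations and the cokernel of $J$.} In \S\ref{TraceSection} we study the trace of the cyclic permutation on the powers of a fibration. It is constant for smooth bundles, and it detects the cokernel of $J$.
\item \emph{Simple equivalences of sphere bundles.} In \S\ref{SphereSection} we show that a simple equivalence of linear sphere bundles over a homotopy $\CP^n$ has trivial class in $G/O$.
\end{enumerate}
The proof of Theorem A then has two steps.
\begin{enumerate}
\item \emph{A circle bundle over $M\times M$.} In \S\ref{ReformulationSection} we state Theorem B, which provides a circle bundle over $M\times M$ that is simply equivalent, over $M$, to $\Sph(TM\oplus\R^2)$. We deduce that $M$ has trivial normal invariant, and hence Theorem A.
\item \emph{A finite dimensional approximation to the path space.} In \S\ref{PathSection} we study the paths that are no longer than a closed geodesic. In \S\ref{FinalSection} we use them to prove Theorem B.
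\end{enumerate}

Several cases of Besse's question are not treated here. For $\CP^2$ the final appeal to surgery is unavailable. For spheres and for the quaternionic and octonionic spaces the geodesics have larger index, so Proposition~\ref{CurvatureProposition} does not apply.

\section{Simple equivalences of bundles}\label{SimpleSection}

By a \emph{bundle} we mean a smooth fibre bundle whose base $B$ and fibre are compact manifolds, possibly with boundary. Maps, homotopies and diffeomorphisms of bundles are fibrewise, and corners are rounded without comment. For a vector bundle $\xi$ we write $\Ball\xi$, $\Sph\xi$ and $S^\xi=\Sph(\xi\oplus\R)$ for its ball bundle, sphere bundle and fibrewise one-point compactification. Pullbacks of $\xi$ are often denoted by $\xi$ too.

\subsection{Simple equivalences and handles}

\begin{definition}
A map of bundles $f\colon E\to E'$ is \emph{simple} if there are vector bundles $\nu\to E$ and $\nu'\to E'$ and a diffeomorphism $\Ball\nu\to\Ball\nu'$ that covers $f$ up to homotopy.
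\end{definition}

We may add any vector bundle to $\nu$, provided that we add the corresponding bundle to $\nu'$. So $\nu$ may be chosen in any stable class, and of arbitrarily large rank. It follows that composites of simple maps are simple, as are homotopy inverses. If $\nu$ is a stable normal bundle along the fibres, then so is $\nu'$.

Let $\xi$ be a vector bundle over $B$. A \emph{$\xi$-handle} is a bundle $\Ball\xi\times_B\Ball\zeta$, where $\zeta$ is another vector bundle over $B$. It is attached to a bundle $E$ along an embedding $\Sph\xi\times_B\Ball\zeta\to\partial E$. The restriction $\Sph\xi\to E$ is the \emph{attaching map}. The union has a collapse map to $S^\xi$.

\begin{lemma}\label{HandleLemma}
Let $B$ be closed, and let $F_1$ and $F_2$ be obtained from $E_1$ and $E_2$ by attaching $\xi$-handles with attaching maps $a_1$ and $a_2$. Suppose that $f\colon E_1\to E_2$ is simple and that $fa_1\simeq a_2$. Then there is a simple map $F_1\to F_2$ that commutes up to homotopy with the collapse maps to $S^\xi$.
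\end{lemma}
\begin{proof}
Replace each $F_i$ by the ball bundle of a stable normal bundle of large rank. We may then assume that $E_1=E_2=E$, that $f$ is the identity, and that the connectivity of $\partial E\to E$ is much larger than $\dim\Sph\xi$. The attaching maps are now homotopic in $\partial E$, and so are isotopic by general position. By isotopy extension we may assume that they are equal.

Let $\mu$ be the normal bundle of $\Sph\xi$ in $\partial E$. The two handles are specified by isomorphisms $\mu\cong\zeta_1$ and $\mu\cong\zeta_2$, where the $\zeta_i$ come from $B$. Choose $\zeta_3\to B$ with $\zeta_1\oplus\zeta_3\cong\zeta_2\oplus\R^N$ and $N$ large. Over $\Sph\xi$ we obtain an isomorphism $\mu\oplus\zeta_3\cong\mu\oplus\R^N$. Since $N$ is large it is homotopic to $1\oplus\beta$ for some $\beta\colon\zeta_3\cong\R^N$. Use $\beta$ to glue $\zeta_3$ on the handle to $\R^N$ on $E$. This gives a vector bundle $\nu\to F_1$, and $\Ball\nu$ is diffeomorphic to $F_2\times D^N$. Each step respects the collapse maps up to homotopy.
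\end{proof}

\subsection{Functions of index at most one}

The next proposition requires no genericity, so the critical points may be degenerate and non-isolated. The relation between handles of small index and partial convexity goes back to Sha \cite{Sha}. For conformal changes that produce negative curvature on manifolds with boundary, compare \cite{Yuan}.

\begin{proposition}\label{CurvatureProposition}
Let $P\to Y$ be a bundle with connected fibres, and let $q\colon P\to\R$ be smooth. Suppose that on each fibre the maximum of $q$ is a regular value whose preimage is the boundary, and that at each critical point the sum of the index and the nullity is at most $1$.
\begin{enumerate}
\item If the fibres are simply connected, then $P$ is the ball bundle of a vector bundle over $Y$.
\item If the fibres have fundamental group $\Z$, then $P$ is the ball bundle of a vector bundle over a smooth circle bundle $Z\to Y$.
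\end{enumerate}
\end{proposition}
\begin{proof}
We will give the fibres metrics of negative curvature with strictly convex boundary. All derivatives are taken along the fibres.

Choose a fibrewise metric $g_0$ and let $H$ be the Hessian of $q$, regarded as a self-adjoint operator. By compactness there are $a,b>0$ such that, at every critical point, the lowest eigenvalue of $H$ is at least $-b$ and all others are at least $a$. Choose a smooth $\psi\colon\R\to[1,\infty)$ that equals $1$ on $[a,\infty)$ and exceeds $2b/a$ on $(-\infty,0]$. Put $g=g_0(\psi(H)-,-)$. At a critical point the eigenvalues of the Hessian with respect to $g$ are the numbers $t/\psi(t)$, for $t$ an eigenvalue of $H$. Any two of them have positive sum. Hence for a large constant $C$ there is $c>0$ such that
\[\tr_\sigma\Hess q+C|dq|^2\geqslant c\]
for every tangent $2$-plane $\sigma$ at every point of $P$, everything being computed with $g$.

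Let $u=Ae^{Cq}$, with $A$ so large that $u\geqslant 1$. Then $du=Cu\,dq$ and $\Hess u=Cu(\Hess q+C\,dq^2)$. The sectional curvatures $K$ of $g$ and $\tilde K$ of $e^{2u}g$ satisfy
\begin{align*}
e^{2u}\tilde K(\sigma)&=K(\sigma)-\tr_\sigma\Hess u-\bigl|du|_{\sigma^\perp}\bigr|^2\\
&\leqslant K(\sigma)-Cu\bigl(\tr_\sigma\Hess q+C|dq|^2\bigr)\leqslant K(\sigma)-Ccu.
\end{align*}
This is negative for large $A$. The second fundamental form of the boundary changes from $\mathrm{II}$ to $e^u(\mathrm{II}+Cu|dq|\,g)$, which is positive definite for large $A$.

The universal cover of each fibre now has unique geodesics between points. A geodesic from an interior point can meet the boundary only transversely. In the first case the fibres are therefore contractible. Choose a smooth section in their interior. The exponential map identifies $P$ with a star-shaped domain in a vector bundle, whose boundary is transverse to the rays, and so with a ball bundle.

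In the second case a generator of the fundamental group of a fibre has a unique axis in the universal cover. The axis lies in the interior, and its quotient is an embedded closed geodesic. Negative curvature makes this geodesic nondegenerate, so it varies smoothly with the fibre and sweeps out a circle bundle $Z$. The normal exponential map of $Z$ identifies $P$ with a ball bundle as before.
\end{proof}

\section{Cyclic permutations and the cokernel of $J$}\label{TraceSection}

Let $SG$ be the space of stable self-maps of spheres of degree one. For a connected finite complex $B$, the group $[B,SG]$ is the finite group of units $1+\tilde\pi^0(B)$ in stable cohomotopy. In \S\ref{FullerSubsection} we associate to $x\in[B,SG]$ a sequence of equivariant cohomotopy classes $\varphi_k(x)$, and say what it means for them to be \emph{constant}. The space $\CokJ$ is recalled in \S\ref{CokSubsection}. The section is devoted to the following result.

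\begin{theorem}\label{CokTheorem}
Let $p$ be a prime and let $x\in[B,SG]$. Suppose that $\varphi_k(x)$ is constant whenever $k$ is a power of $p$, and that the $p$-primary part of $x$ lifts to $\CokJ$. Then the $p$-primary part of $x$ is trivial.
\end{theorem}

\subsection{The Fuller trace}\label{FullerSubsection}

Let $C=C_k$ be the subgroup of the circle $\T$ generated by $g=e^{2\pi i/k}$. For a finite complex $X$ with trivial action, let $\pi^\ast_C(X)$ denote genuine equivariant stable cohomotopy \cite{LMS}. We call a class \emph{constant} if it lies in the image of the inflation map $\pi^\ast(X)\to\pi^\ast_C(X)$.

Let $Y\to X$ be a fibration with a section whose fibres are finite complexes. Then $C$ permutes the factors of the fibrewise smash power $Y^{\wedge k}$. Since $C$ is abelian, $g$ is an equivariant self-map. We write
\[\chi_k(Y)\in\pi^0_C(X)\]
for its trace in parametrised $C$-spectra. This is the \emph{Fuller trace} of the identity \cite{MP}. For a bundle $E$, the class $\chi_1(E_+)$ is the Becker--Gottlieb index. We use the standard identification of traces with fixed point indices \cite[Chapter III]{LMS}, \cite{Malkiewich}.

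\begin{lemma}\label{TraceLemma}
We have $\chi_k(Y\wedge Y')=\chi_k(Y)\chi_k(Y')$ and $\chi_k(Y\vee Y')=\chi_k(Y)+\chi_k(Y')$. If $E\to X$ is a smooth bundle, then $\chi_k(E_+)$ is the inflation of $\chi_1(E_+)$.
\end{lemma}
\begin{proof}
Traces are multiplicative, which gives the first formula. The power $(Y\vee Y')^{\wedge k}$ is the wedge of $Y^{\wedge k}$, $Y'^{\wedge k}$ and terms induced from proper subgroups $C'$. On an induced term $g$ covers a map of $C/C'$ without fixed points, and so has trace zero. This gives the second formula.

For the last statement we may thicken $E$ to a codimension zero submanifold of $X\times\R^N$. Choose a compactly supported vertical vector field $v$ on $X\times\R^N$ that points inwards along the boundaries of the fibres. For small $\delta$ the map $1+\delta v$ sends $E$ into its interior and is homotopic to the identity. So $\chi_k(E_+)$ is the index of the zeros of
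\[\Psi_1(y)=y-g\bigl(y+\delta v(y)\bigr)\]
on the $k$-th fibrewise power of the interior of $E$. Here $v$ is applied to each coordinate. Write $y=\bar y+z$, with $\bar y$ on the diagonal and $z$ orthogonal to it, and put
\[\Psi_s(y)=(1-sg)z-\delta v(\bar y)-s\delta g\bigl(v(y)-v(\bar y)\bigr),\qquad 0\leqslant s\leqslant 1.\]
On the complement of the diagonal $g$ is orthogonal and has no eigenvalue $1$, so $|(1-sg)z|\geqslant c|z|$ for some $c>0$. Also $|v(y)-v(\bar y)|$ is bounded by a multiple of $|z|$. Hence for small $\delta$ each $\Psi_s$ vanishes only where $z=0$ and $v(\bar y)=0$, which is a compact set. The index of $\Psi_1$ therefore equals that of $\Psi_0(y)=z-\delta v(\bar y)$, and this is the inflation of $\chi_1(E_+)$.
\end{proof}

If $E$ has a section, then $\Sigma E_+\simeq S^1\vee\Sigma E$. Since $\chi_k(S^1)$ is a unit, the lemma gives $\chi_k(E_+)=1+\chi_k(E)$. Taking $E$ to be a circle we find $\chi_k(S^1)=-1$, and so in general
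\begin{equation}\label{SectionEquation}
\chi_k(E_+)=1-\chi_k(\Sigma E).
\end{equation}

\begin{definition}
Represent $x\in[B,SG]$ by a pointed self-map of $B\times S^N$ with $N$ even. Its mapping torus defines a pointed spherical fibration $\sigma(x)$ over $B\times S^1$. Using the splitting $\pi^0_C(B\times S^1)=\pi^0_C(B)\oplus\pi^{-1}_C(B)$, define $\varphi_k(x)\in\pi^{-1}_C(B)$ by
\[\chi_k(\sigma(x))=1+\varphi_k(x).\]
\end{definition}

Stably $\sigma(xx')\simeq\sigma(x)\wedge\sigma(x')$, and products vanish on the summand $\pi^{-1}_C(B)$. So $\varphi_k$ is a natural homomorphism.

To compute it we use an additive operator $d\colon\pi^0_C(B)\to\pi^{-1}_C(B)$. Represent a class by $w\colon B_+\wedge S^U\to S^U$, where $U$ is a complex representation. Choose a path $g_s$ of equivariant unitary maps of $U$ from $1$ to $g$. The maps $g_swg_s^{-1}$ form a loop, whose class in $\pi^0_C(B\times S^1)$ we call $w+dw$. Another choice of path conjugates this class by a unit, and so does not change it.

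\begin{lemma}\label{DlogLemma}
Let $w=x^{\wedge k}\in\pi^0_C(B)$. Then $2\varphi_k(x)=\pm 2w^{-1}dw$, where the sign depends only on conventions.
\end{lemma}
\begin{proof}
The power $W=\sigma(x)^{\wedge k}$ is the mapping torus of $w$, and is invertible. Thus $g$ acts on it as multiplication by a unit $\gamma$, and $\chi_k(\sigma(x))=\gamma\cdot\tr(1_W)$. The trace of the identity of an invertible object is the unit by which the symmetry acts on $W\wedge W$. Its square is $1$, and so $1+2\varphi_k(x)=\gamma^2$.

The path $g_s$ deforms $g$ to the identity on each fibre of the mapping cylinder. After this deformation we have the automorphism of $W$ that is the identity on the cylinder, and whose compatibility with the gluing map $w$ is given by the loop $g_swg_s^{-1}$ or its reverse. That automorphism is multiplication by $w^{-1}(w\pm dw)$. So $\gamma^2=1\pm 2w^{-1}dw$.
\end{proof}

\subsection{A logarithm}\label{LogSubsection}

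For the rest of this section everything is localised at $p$, and $k>1$ is a power of $p$. Braces denote groups of stable maps.

By the tom Dieck splitting, $\pi^{-1}_C(B)$ is the sum of $\{\Sigma B_+,BC_+\}$ and the classes inflated from $C/C_p$. Let $\fr$ denote projection to the first summand, the \emph{free part}. It is a finite group, and $\fr$ vanishes on constant classes. The circle transfers $\Sigma B\T_+\to (BC_k)_+$ give a $p$-adic equivalence from $\Sigma B\T_+$ to the homotopy limit of the spectra $(BC_k)_+$ under transfer maps \cite{BHM}, \cite[\S4.4]{Madsen}. Consequently
\begin{equation}\label{LimitEquation}
\{B_+,B\T_+\}\otimes\Z_p\cong\lim_k\,\{\Sigma B_+,(BC_k)_+\}.
\end{equation}

Fix a free ultrafilter on the powers of $p$; this saves us from comparing the $\varphi_k$ with one another. For each $k_0$, the images of the classes $\fr\,\varphi_k(x)$ in the finite group $\{\Sigma B_+,(BC_{k_0})_+\}$ have a limit along the ultrafilter. These limits form an element of \eqref{LimitEquation}. Apply the projection $B\T_+\to S^0$ to it and call the result $\lambda(x)$. By naturality $\lambda(x)$ vanishes at a point of $B$, so we have a natural homomorphism
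\[\lambda\colon[B,SG]\to\tilde\pi^0(B).\]
Since $Q_0S^0$ has finite homotopy groups, $\lambda$ is induced by a map $SG\to Q_0S^0$. By construction, $\lambda(x)=0$ if all the $\varphi_k(x)$ are constant.

Let $G$ be a finite $p$-group, with Burnside ring $A(G)$ and augmentation ideal $I(G)$. The Segal conjecture \cite{Carlsson} identifies $\tilde\pi^0(BG)$ with $I(G)\otimes\Z_p$, and so identifies $[BG,SG]$ with $1+I(G)\otimes\Z_p$. An element $u$ of $A(G)\otimes\Z_p$ is determined by its \emph{marks} $u(H)\in\Z_p$, which count fixed points of subgroups $H$. The next proposition shows that $\lambda$ resembles Oliver's integral logarithm \cite{Oliver}.

\begin{proposition}\label{LogProposition}
Let $V=(\Z/p)^r$ with $r\geqslant 2$, and let $u\in A(V)$ have mark $t=1+|V|$ at $V$ and mark $1$ at each proper subgroup. Then
\[\lambda(u)(V)=\pm(1-p^{r-1})\log t,\]
where $\log$ is the $p$-adic logarithm.
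\end{proposition}
\begin{proof}
Represent $u$ by a self-map of a representation sphere. Its $k$-th smash power is an element $w\in A(V\times C)$ with marks
\begin{equation}\label{MarksEquation}
w(\Gamma)=u(\Gamma\cap V)^{[V\times C\,:\,V\Gamma]}.
\end{equation}
It has augmentation $1$, so it is a $p$-local unit. The definition of $d$ makes sense in the equivariant stable stems of $V\times C$, and commutes with the Borel construction for $V$ and with geometric fixed points. Put $y=w^{-1}dw\in\pi_1^{V\times C}$. By Lemma~\ref{DlogLemma}, on each finite skeleton of $BV$ the class $p\varphi_k(u)$ is the image of $\pm py$.

The tom Dieck splitting reads
\[\pi_1^{V\times C}=\bigoplus_\Gamma\pi_1^s\bigl((BW_\Gamma)_+\bigr)=\bigoplus_\Gamma(\pi_1^s\oplus W_\Gamma),\qquad W_\Gamma=(V\times C)/\Gamma.\]
Applied to the orbit $(V\times C)/\Gamma$, the loop defining $d$ traces out the covering of the circle with monodromy $g$. So $d$ sends this orbit to an element of the summand of $\Gamma$ whose $W_\Gamma$ component is $g$.

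The summands with $\Gamma\cap C\neq 1$ are inflated from $V\times C/C_p$, and do not contribute to the free part. The remaining $\Gamma$ are the graphs of homomorphisms $\theta\colon H\to C_p$ with $H\leqslant V$, and they do not depend on $k$. For such a $\Gamma$, let $\beta_\Gamma\in\{BV_+,B\T_+\}$ be the transfer to $BH$ followed by $B\theta$. Its circle transfer is represented by the framed $1$-manifold $(V\times\T)/\Gamma$. The class $[\Gamma]$ of this manifold lies in the summand of $\Gamma$, and has $W_\Gamma$ component $g$. Since $W_\Gamma$ is generated by $g$ and elements of order $p$, the component of $py$ in that summand is $b_\Gamma[\Gamma]$ for some integer $b_\Gamma$ depending on $k$. Passing to the limit in \eqref{LimitEquation}, and noting that $\beta_\Gamma$ projects to $[V/H]$, we obtain
\begin{equation}\label{SumEquation}
p\lambda(u)=\pm\sum_\Gamma\Bigl(\lim_k b_\Gamma\Bigr)[V/H].
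\end{equation}
The limits are taken in $\Z_p$ along the ultrafilter. Only the terms with $H=V$ affect the mark at $V$.

So let $\Gamma$ be the graph of $\theta\colon V\to C_p$. Then $W_\Gamma=C$. Taking geometric $\Gamma$-fixed points gives $w'\in A(C)$ and $y'\in\pi_1^C$ with $w'y'=dw'$. Let $h\colon\pi_1^C\to H_1(BC)=\Z/k$ be the Hurewicz map on the free part. Then $b_\Gamma\equiv p\,h(y')$ modulo $k$. Multiplication by an orbit $C/C'$ is restriction followed by transfer, and so multiplies $h$ by $[C:C']$. Thus $h(w'y')=w(\Gamma)h(y')$. On the other hand $h(dw')$ is the number of free orbits in $w'$. Since $\Gamma C_p=V\times C_p$, we find that
\[w(\Gamma)\,h(y')\equiv\frac{w(\Gamma)-w(V\times C_p)}{k}\pmod k.\]
By \eqref{MarksEquation} we have $w(V\times C_p)=t^{k/p}$, while $w(\Gamma)$ is $t^k$ if $\theta$ is trivial and $1$ otherwise. Hence $b_\Gamma$ tends to $(p-1)\log t$ for the trivial $\theta$, and to $-\log t$ for each of the other $p^r-1$ homomorphisms. The sum is $(p-p^r)\log t$, and the result follows from \eqref{SumEquation}.
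\end{proof}

\subsection{Proof of Theorem~\ref{CokTheorem}}\label{CokSubsection}

We recall the splitting of $SG$ at $p$; see \cite[Chapter V, \S4]{May}. Let $l=3$ if $p=2$, and otherwise let $l$ generate $(\Z/p^2)^\times$. Let $J$ be the fibre of $\psi^l-1\colon BO\to B\Spin$, and let $J_\otimes$ be the fibre of $\psi^l/1\colon BO_\otimes\to B\Spin_\otimes$. There are maps
\[J\xrightarrow{\alpha}SG\xrightarrow{\varepsilon}J_\otimes\]
with the following properties, in which $\iota\colon\CokJ\to SG$ is the fibre of $\varepsilon$.
\begin{enumerate}
\item The composite $\Spin\to J\to SG$ is the $J$-homomorphism. The composite $SG\to J_\otimes\to BO_\otimes$ is the \emph{$KO$-degree} $\kappa$, induced by the unit of $KO$.
\item The composite $\varepsilon\alpha$ is a homotopy equivalence, and so is the product map $\iota\cdot\alpha\colon\CokJ\times J\to SG$.
\item The reduced $K$-theory of $\CokJ$ vanishes \cite{HS}.
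\end{enumerate}
By the third property, $\CokJ$ and its square are acyclic for every $KO$-module theory. In particular all maps from them to $J_\otimes$ are null.

For a finite $p$-group $G$ put $U(G)=[BG,\CokJ]$. By the second property this is a subset of $[BG,SG]$. By the third it is closed under products and inverses. The third property also shows that $1+\lambda\colon SG\to SG$ restricts, up to homotopy, to a map
\[f\colon\CokJ\to\CokJ.\]

Let $\mathcal K$ be the space of $\Q_p$-valued functions on conjugacy classes of subgroups of $G$ that vanish on cyclic subgroups. By the completion theorem \cite{AS}, $\kappa(u)=1$ if and only if the marks of $u$ lie in $1+\mathcal K$. Such $u$ form a compact open subgroup of $1+\mathcal K$. For these $u$ the class $\varepsilon(u)$ comes from $[BG,\Spin]$, which is finite. So by the splitting $U(G)$ has finite index in this subgroup, and is itself compact and open in $1+\mathcal K$.

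\begin{lemma}\label{TorsionLemma}
The group $U(G)$ is torsion-free.
\end{lemma}
\begin{proof}
The marks of $u\in U(G)$ are congruent to $1$ modulo $p$, which proves the lemma for odd $p$. Let $p=2$ and suppose that $u\neq 1$ has finite order, so that its marks are $\pm1$. After restricting to a subgroup we may assume that $u(G)=-1$ and that all other marks are $1$.

Let $\Phi$ be the Frattini subgroup of $G$ and let $R$ be the real regular representation of $G/\Phi$. The dimension of $R^H$ is $[G:H\Phi]$, which is odd only for $H=G$. So $u$ is the class of $-1\colon S^R\to S^R$. It is therefore the image under the $J$-homomorphism of
\[z=\eta[R]\in\widetilde{KO}^{-1}(BG)=[BG,SO].\]
The obstruction to lifting $z$ to $\Spin$ lies in $H^1(BG;\Z/2)$. It depends only on $u$, since $\pi_1SO=\pi_1SG$, and it is detected on cyclic subgroups, where $u$ is trivial. So $z$ lifts. Since $\varepsilon(u)$ is trivial, the first two properties above show that this lift becomes trivial in $[BG,J]$. Thus $z$ lies in the image of $\psi^3-1$.

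Now $KO^{-1}(BG)$ is an $\mathbb{F}_2$-vector space with basis the $\eta[R_i]$, for $R_i$ irreducible of real type \cite{AS}. The operation $\psi^3$ permutes this basis and fixes the trivial representation. So the coefficient of the trivial representation vanishes on the image of $\psi^3-1$. For $z$ that coefficient is $1$, which is a contradiction.
\end{proof}

\begin{lemma}\label{BijectionLemma}
The map $f$ induces a bijection $U(G)\to U(G)$.
\end{lemma}
\begin{proof}
The homomorphism $\lambda\colon U(G)\to\mathcal K$ is continuous. So it has the form $\Lambda\circ\log$, where $\log$ is applied to each mark and $\Lambda$ is a linear endomorphism of $\mathcal K$. Since $\lambda$ commutes with restriction, $\Lambda$ is triangular with respect to inclusion of subgroups.

The diagonal entry at a noncyclic subgroup $H$ can be computed from an element of $[BH,SG]$ whose only nontrivial mark is at $H$. One such element is obtained by inflating the element of Proposition~\ref{LogProposition} from the Frattini quotient of $H$, which has rank $r\geqslant 2$. So the entry is $\pm(1-p^{r-1})$, and $\det\Lambda$ is a $p$-adic unit.

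With Lemma~\ref{TorsionLemma} this shows that $u\mapsto 1+\lambda(u)$ is injective on $U(G)$. Its Jacobian has $p$-adic absolute value $1$, so it preserves additive Haar measure. Its image is thus a compact subset of full measure in the compact open set $U(G)$, and must be all of $U(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CokTheorem}]
By the Barratt--Priddy theorem, $H_\ast(SG;\mathbb{F}_p)$ is spanned by the images of maps from classifying spaces of symmetric groups, and hence of their Sylow $p$-subgroups. The same holds for the retract $\CokJ$. By Lemma~\ref{BijectionLemma} each map $BG\to\CokJ$ factors through $f$. So $f$ is surjective on mod $p$ homology, and is bijective because that homology has finite type. Since $\CokJ$ is a simple space whose homotopy groups are finite $p$-groups, $f$ is a homotopy equivalence.

Now let $x=\iota c$ be as in the theorem. Then $\iota fc=1+\lambda(x)=1$. Since $\iota f$ has a left inverse, $c$ is trivial.
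\end{proof}

\section{Simple equivalences of sphere bundles}\label{SphereSection}

A fibre homotopy equivalence $\Sph\xi\to\Sph\omega$ of linear sphere bundles over $B$ has a class in $[B,G/O]$. The class vanishes when the equivalence is stably homotopic to a linear one.

\begin{theorem}\label{SphereTheorem}
Let $B$ be a closed manifold homotopy equivalent to $\CP^n$. Let $\xi\to B$ be a real vector bundle of rank $2n+2$ and let $\omega\to B$ be a complex vector bundle of rank $n+1$. If $f\colon\Sph\xi\to\Sph\omega$ is simple, then its class in $[B,G/O]$ vanishes.
\end{theorem}

We will use three facts about $B$. First, $[B,SO]=\widetilde{KO}^{-1}(B)=0$. Second, the torsion subgroup of $\widetilde{KO}(B)$ is $\Z/2$ if $n\equiv1$ modulo $4$, and is zero otherwise. For both see \cite{Fujii}. Third, when $n$ is odd $B$ is spin. The degree one map $\pi\colon B\to S^{2n}$ is then injective on reduced cohomology with coefficients in any $KO$-module, because integration over $B$ is a left inverse. In particular the torsion of $\widetilde{KO}(B)$ is pulled back along $\pi$.

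\begin{lemma}
The real vector bundles $\xi$ and $\omega$ are isomorphic.
\end{lemma}
\begin{proof}
A bundle $E$ with orientable fibres over the simply connected base $B$ has higher Franz--Reidemeister torsion classes $\tau_{2j}(E)\in H^{4j}(B;\R)$ for $j\geqslant 1$. They are invariant under diffeomorphism and under passage to an oriented ball bundle over $E$. Moreover $\tau_{2j}(\Sph\xi)$ is $\pm\frac12\zeta(2j+1)$ times the degree $4j$ part of $\mathrm{ch}(\xi\otimes\mathbb{C})$, with a sign that depends only on $j$ and the rank. See \cite{Igusa}. It follows that $\xi-\omega$ is a torsion element of $\widetilde{KO}(B)$.

This element is fibre homotopy trivial, so $2$-locally it has the form $(\psi^3-1)y$ with $y\in\widetilde{KO}(B)_{(2)}$ \cite[III]{Adams}. Since $\psi^3-1$ is rationally injective, $y$ is torsion. The torsion subgroup has order at most two and is fixed by $\psi^3$, so $\xi-\omega=0$. The rank exceeds $\dim B$, and so $\xi\cong\omega$.
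\end{proof}

We may therefore regard $f$ as a simple self-map of $\Sph\omega$. After composing with a reflection we may assume that it has degree one. It then has a stable class $x\in[B,SG]$, which lifts its class in $[B,G/O]$. We will show that $x=1$.

\begin{lemma}\label{TorusLemma}
Each $\varphi_k(x)$ is constant. The class $\varphi_1(x)\in\pi^{-1}(B)$ is sent to zero by the unit map of the algebraic $K$-theory spectrum $K(\R)$.
\end{lemma}
\begin{proof}
Since $f$ is simple, it is covered up to homotopy by a self-diffeomorphism of the ball bundle of a stable normal bundle of $\Sph\omega$. The mapping torus of this diffeomorphism is a smooth bundle $E\to B\times S^1$. Its fibres are homotopy $(2n+1)$-spheres, so it has a section, and stably $\Sigma E\simeq S^\omega\wedge\sigma(x)$.

Scalar multiplication gives a nowhere zero vertical vector field on $\Sph\omega$, so that $\chi_1(\Sph\omega_+)=0$. By Lemma~\ref{TraceLemma} and \eqref{SectionEquation} we have $\chi_k(S^\omega)=1$, and then
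\[\chi_k(E_+)=1-\chi_k(S^\omega)\chi_k(\sigma(x))=-\varphi_k(x).\]
Lemma~\ref{TraceLemma} now proves the first claim.

The index theorem of Dwyer, Weiss and Williams \cite{DWW} says that, for a smooth bundle $E$, the image of $\chi_1(E_+)$ in $K(\R)$-cohomology is the alternating sum of the local systems formed by the real homology groups of the fibres. Here these are two trivial systems of rank one, in degrees $0$ and $2n+1$. They cancel, which proves the second claim.
\end{proof}

\begin{lemma}\label{DegreeLemma}
The $KO$-degree $\kappa(x)$ is $1$.
\end{lemma}
\begin{proof}
Suppose not. Since $\kappa(x)-1$ is torsion, we must have $n=4j+1$. Adams \cite[IV]{Adams} constructed $\mu\in\pi^s_{8j+2}$ such that $\mu$ has nonzero image in $\pi_{8j+2}KO$ and the real $e$-invariant of $\eta\mu$ is $\frac12\in\Q/\Z$. Put $x_\mu=1+\pi^\ast\mu$. Then $x=x_\mu x'$ with $\kappa(x')=1$. Since $[B,\Spin]=0$, the class $\varepsilon(x')$ is trivial at each prime, and so each primary part of $x'$ lifts to $\CokJ$.

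We use Quillen's observation \cite{Quillen} that the $e$-invariant factors through algebraic $K$-theory. The map of spectra $K(\R)\to KO$ is rationally zero in positive degrees, because flat bundles have vanishing rational Pontryagin classes. On the $0$-connected cover of $K(\R)$ it therefore lifts to $\Sigma^{-1}KO$ with coefficients in $\Q/\Z$. On the $0$-connected cover of the sphere spectrum such a lift is unique, and it is the real $e$-invariant
\[e\colon\pi^{-1}(B)\to KO^{-2}(B;\Q/\Z).\]
By Lemma~\ref{TorusLemma} we have $e\varphi_1(x)=0$. We also have $e\varphi_1(x')=0$, by naturality and because $\CokJ$ is acyclic for $KO$-module theories.

On homotopy groups $\varphi_1$ is multiplication by $\eta$ \cite{BW}. Therefore $e\varphi_1(x_\mu)=\pi^\ast e(\eta\mu)$, which is nonzero since $\pi^\ast$ is injective. This contradicts the additivity of $e\varphi_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SphereTheorem}]
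By Lemma~\ref{DegreeLemma} and the vanishing of $[B,\Spin]$, each primary part of $x$ lifts to $\CokJ$. By Lemma~\ref{TorusLemma} and Theorem~\ref{CokTheorem} each is trivial. So $x=1$.
\end{proof}

\section{Statement of Theorem B and proof of Theorem A}\label{ReformulationSection}

We now state the consequence of the Zoll condition that we need, and deduce Theorem A from it. A bundle over $M\times M$ will also be regarded as a bundle over $M$ by projection to the first factor. If $E\to M\times M$ is a principal circle bundle with a section $s$ over the diagonal, then $s$ is a section of $E\to M$. Its normal bundle is $TM\oplus\R$, and collapsing the complement of a tubular neighbourhood gives a map
\[c\colon E\to S^{TM\oplus\R}=\Sph(TM\oplus\R^2)\]
of bundles over $M$.

\begin{TheoremB}
Let $M$ be as in Theorem A. Then there is a principal circle bundle $E\to M\times M$, with a section over the diagonal, for which $c$ is simple.
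\end{TheoremB}

This theorem is proved in \S\ref{FinalSection}.

\begin{proof}[Proof of Theorem A]
A fibre of $E\to M$ is a homotopy $(m+1)$-sphere, and is also a principal circle bundle over $M$. The Gysin sequence shows that $m=2n$ and that this circle bundle is classified by a homotopy equivalence $h\colon M\to X$, where $X=\CP^n$.

Let $\gamma\to X$ be the tautological bundle, and put
\[\omega=\mathrm{Hom}(h^\ast\gamma,\mathbb{C}^{n+1}),\qquad E_0=\Sph\omega.\]
Then $E_0$ is a circle bundle over $M\times X$, whose fibre over $(x,l)$ consists of the isometries $\gamma_{h(x)}\to l$. The Euler class of $E$ is determined by its restrictions to $\{x\}\times M$ and to the diagonal, so $E\cong(1\times h)^\ast E_0$. Let $H\colon E\to E_0$ be the resulting map, and let $c_0\colon E_0\to S^{h^\ast TX\oplus\R}$ be the collapse onto the section $Hs$. Since $E_0$ is a linear sphere bundle, $c_0$ is homotopic to a linear isomorphism. We will show that $H$ is simple, and that $c_0Hc^{-1}$ represents the normal invariant of $h$.

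Embed $X$ in the interior of $M\times D^a$, with $a$ large, by a homotopy inverse of $h$. Let $\nu$ be the normal bundle. As in \cite{Mazur}, the $h$-cobordism theorem gives a diffeomorphism $\Phi\colon M\times D^a\to\Ball\nu$ that covers $h$ up to homotopy. Pulling back the circle bundle $E_0$ gives a diffeomorphism over $M$
\[\tilde\Phi\colon E\times D^a\to\Ball(\nu|E_0)\]
that covers $H$ up to homotopy. Thus $H$ is simple.

Let $\tau$ be the composite $\Th(\nu)\cong M_+\wedge S^a\to S^a$. It is a fibre homotopy trivialisation of $\nu$, and $\tau^{-1}(0)=M$. So $(\nu,\tau)\in[X,G/O]$ is, up to the sign convention, the normal invariant of $h$ \cite[Chapter 2]{MM}. In the rest of this paragraph Thom spaces and smash products are fibrewise over $M$. Define
\[\Theta\colon\Th(\nu|E_0)\to (E_0)_+\wedge S^a\]
by the projection and $\tau$. Then $\Theta\tilde\Phi\simeq H_+\wedge 1$, as one sees by shrinking $D^a$ in the first coordinate. Let $c'\colon\Th(\nu|E_0)\to S^{h^\ast TX\oplus\R\oplus h^\ast\nu}$ be the collapse onto the section $Hs$. Then $(c_0\wedge1)\Theta\simeq(1\wedge h^\ast\tau)c'$. The diffeomorphism $\tilde\Phi$ takes the section $(s,0)$ to one homotopic to $Hs$. So $c'\tilde\Phi\simeq\beta(c\wedge1)$, where
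\[\beta\colon TM\oplus\R\oplus\R^a\to h^\ast TX\oplus\R\oplus h^\ast\nu\]
is a linear isomorphism obtained from its derivative. Together these homotopies give
\[c_0H\wedge1\simeq(1\wedge h^\ast\tau)\,\beta\,(c\wedge1).\]
The map $c\colon E_+\to S^{TM\oplus\R}$ has a stable right inverse. It follows that $c_0Hc^{-1}$ is stably homotopic to $(1\wedge h^\ast\tau)\beta$, so its class in $[M,G/O]$ is $h^\ast(\nu,\tau)$.

By Theorem B the map $Hc^{-1}\colon\Sph(TM\oplus\R^2)\to\Sph\omega$ is simple. By Theorem~\ref{SphereTheorem} its class vanishes. So the normal invariant of $h$ is trivial, and $h$ is normally cobordant to the identity of $X$. Since $L_{2n+1}(\Z)=0$, surgery turns the cobordism into an $h$-cobordism. As $2n\geqslant 6$, it follows that $M$ is diffeomorphic to $X$.
\end{proof}

\section{A finite dimensional approximation to the path space}\label{PathSection}

It remains to prove Theorem B. For the Fubini--Study metric the circle bundle is easy to see: two distinct points lie on a unique projective line, and within it they are joined by a circle's worth of circular arcs. In this section we find a thickened version of these circles for any Zoll metric. Throughout, $M$ is as in Theorem A and $F$ is a Zoll Finsler metric whose geodesics have least period $1$.

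\subsection{Broken extremals}

We begin by smoothing $F^2$ along the zero section. Choose a Riemannian metric with $|v|\leqslant F(v)/2$, and let $\rho$ be its distance function. Let $L_1$ be a regularised maximum of $F^2$ and $|v|^2+\frac12$. Then $L_1$ is smooth and fibrewise strongly convex, $L_1\geqslant F^2$ with equality where $F\geqslant1$, and $L_1=|v|^2+\frac12$ near the zero section. Put $L(v)=\delta^2L_1(v/\delta)$ for a small $\delta<\frac14$. The \emph{action} of a path $\gamma\colon[0,1]\to M$ is $\int L(\dot\gamma)$. It is at least the square of the length.

By conservation of energy there are two kinds of extremal. The first are the geodesics of $F$ with constant speed greater than $\delta$; their action is the square of their length. The second satisfy $F(\dot\gamma)\leqslant\delta$ throughout, and have action at most $\delta^2$. These are reparametrised extremals of $L_1$ with bounded speed and duration $\delta$. We take $\delta$ so small that they have no conjugate points, and that loops of length at most $2\delta$ can be contracted radially to their basepoints.

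We use the usual approximation by broken extremals \cite[Chapter 4]{Mazzucchelli}. For large $N$, the least action of a path of duration $1/N$ between two nearby points is a smooth function of those points. Let $q(x_0,\ldots,x_N)$ be the sum of these least actions over consecutive pairs, and put
\[D=\{q\leqslant1\}\subset M^{N+1}.\]
This set is compact and $q$ is smooth near it. When $x_0$ and $x_N$ are fixed, the critical points of $q$ are the extremals, with their usual index and nullity. The sublevel sets of $q$ are homotopy equivalent to those of the action. When only $x_0$ is fixed, a critical point is an extremal with zero final momentum. So the only one is the constant path, which is a nondegenerate minimum. We regard $\rho$ as the function $\rho(x_0,x_N)$ on $D$.

A unit speed geodesic $\gamma$ from $x$ satisfies $\gamma(t)=\gamma(t-1)$. So we can fix $s\in(0,\frac12)$ with the following properties for every $x$. The map $(\dot\gamma(0),t)\mapsto\gamma(t)$, for $1-s\leqslant t<1$, is a diffeomorphism onto a punctured closed neighbourhood of $x$, and $\rho(x,\gamma(t))$ has negative derivative in this range. Fix $\epsilon>0$, less than the injectivity radius of $\rho$, such that the closed $\epsilon$-ball about $x$ always lies in the interior of this neighbourhood. Put $b=(1-s)^2$.

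\begin{definition}
Let $Y=\{\rho\geqslant\epsilon\}$ and $Y'=\{\rho\leqslant\epsilon\}$ in $M\times M$. We identify $Y'$ with $\Ball TM$. Define subsets of $D$ by
\[P=\{\rho\geqslant\epsilon,\ q\leqslant1\},\qquad Q=\{\rho\leqslant\epsilon,\ q\leqslant b\}.\]
\end{definition}

A geodesic of length $1$ has $\rho=0$, and one of length $1-s$ has $\rho>\epsilon$. So $1$ is a regular value of $q$ on each fibre of $P\to Y$, and $b$ is a regular value on each fibre of $Q\to Y'$. Both maps are therefore smooth bundles.

\subsection{The bundles $P$ and $Q$}

Let $LM$ denote the free loop space and $LM^{\leqslant a}$ the subspace of loops of action at most $a$. There are no closed extremals with action strictly between $\delta^2$ and $1$. So $LM^{\leqslant b}$ deforms into $LM^{\leqslant 2\delta^2}$, and then within $LM$ into the constant loops. Since $M$ is simply connected,
\begin{equation}\label{ShortEquation}
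\pi_1(LM^{\leqslant b})\to\pi_1(LM)\text{ is the trivial map.}
\end{equation}
Recall also that $\pi_2(M)=\pi_1(\Omega M)\to\pi_1(LM)$ is an isomorphism.

\begin{lemma}\label{IndexLemma}
At each critical point of $q$ on a fibre of $P\to Y$ or $Q\to Y'$, the sum of the index and the nullity is at most $1$.
\end{lemma}
\begin{proof}
Along every unit speed geodesic, time $1$ is conjugate to time $0$ with multiplicity $m-1$. As this nullity is constant, the number $i$ of conjugate points in $(0,1)$, counted with multiplicity, is the same for all geodesics. Suppose that $i\geqslant2$. Then each closed extremal of action greater than $b$ has index at least $2$, even among loops with the same basepoint. By Morse theory the map \eqref{ShortEquation} is surjective. This is impossible since $\pi_2(M)\neq0$. So $i\leqslant1$.

The critical points in question are geodesics of length less than $1$, or extremals without conjugate points. The lemma now follows from the Morse index theorem.
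\end{proof}

\begin{lemma}\label{FibreLemma}
The fibres of $P\to Y$ are connected with fundamental group $\Z$. The fibres of $Q\to Y'$ are connected and simply connected.
\end{lemma}
\begin{proof}
Geodesics of length greater than $1$ have index at least $m-1\geqslant 4$. So the inclusion of a fibre $P_{x,y}$ into the space $\Omega_{x,y}$ of all paths from $x$ to $y$ is an isomorphism on $\pi_0$ and $\pi_1$. Thus $P_{x,y}$ is connected with fundamental group $\pi_2(M)$. By Lemma~\ref{IndexLemma}, a Morse function close to $q$ has only critical points of index $0$ and $1$. So this fundamental group is free. Being abelian and nontrivial, it is $\Z$.

The fibre $Q_{x,x}$ lies in $LM^{\leqslant b}$. By \eqref{ShortEquation} each of its components maps trivially to $\pi_1(\Omega_{x,x})$. Since $Q$ is a bundle, the same is true of every $Q_{x,y}$.

Now take $\rho(x,y)=\epsilon$. Exactly one geodesic from $x$ to $y$ has length between $1-s$ and $1$, and it is nondegenerate. So $P_{x,y}$ is obtained from $Q_{x,y}$ by attaching a single cell of dimension at most $1$. It is a $1$-cell, because $P_{x,y}$ is connected and $Q_{x,y}$ is nonempty. The fundamental group of each component of $Q_{x,y}$ therefore injects into $\pi_1(P_{x,y})=\pi_1(\Omega_{x,y})$, and so is trivial. Finally $Q_{x,y}$ is connected, since otherwise $P_{x,y}$ would be simply connected.
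\end{proof}

\begin{lemma}\label{BallLemma}
As a bundle over $M$, the union $P\cup Q$ is the ball bundle of a vector bundle.
\end{lemma}
\begin{proof}
All derivatives are taken with $x_0$ fixed. The boundary of a fibre has three faces:
\[\{q=1,\ \rho\geqslant\epsilon\},\qquad\{q=b,\ \rho\leqslant\epsilon\},\qquad\{b\leqslant q\leqslant1,\ \rho=\epsilon\}.\]
Suppose that $dq=t\,d\rho$ at a point of the third face. That point is an extremal, and so is a geodesic with length strictly between $1-s$ and $1$. In particular the faces meet transversely. Prolonging the geodesic increases $q$ and decreases $\rho$, so $t<0$. Hence at each point of the third face there is a vector $v$ with $dq(v)>0$ and $d\rho(v)<0$.

By a partition of unity we obtain a vertical vector field $v$ on $D$ with $dq(v)>0$ away from the constant paths, and with $d\rho(v)<0$ on the third face. We may take it to be radial near the constant paths, in coordinates given by the fibrewise Morse lemma. It points out of $P\cup Q$ along all three faces, and so along the rounded boundary. Every backward trajectory tends to a constant path, and every nonconstant forward trajectory reaches the boundary. The flow therefore identifies $P\cup Q$ with a small ball bundle about the constant paths.
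\end{proof}

\section{Proof of Theorem B}\label{FinalSection}

We now combine the description of $P$ and $Q$ with the general results of \S\ref{SimpleSection}.

\begin{proof}[Proof of Theorem B]
By Lemmas~\ref{IndexLemma} and \ref{FibreLemma} we may apply Proposition~\ref{CurvatureProposition} to both $P$ and $Q$. It shows that $P$ is a ball bundle over a circle bundle $Z\to Y$. In particular $P\to Z$ is a simple map of bundles over $M$. Since $Y$ is simply connected, $Z$ can be made into a principal circle bundle.

It also shows that $Q$ is the ball bundle of a vector bundle over $Y'=\Ball TM$. That vector bundle is pulled back from $M$, so $Q$ is a $TM$-handle. It is attached to the face $\rho=\epsilon$ of $P$, and the attaching map is a section of $P\to Y$ over $\partial Y=\Sph TM$. Projecting to $Z$ gives a section of $Z$ over $\partial Y$. Use this section to trivialise $Z$ there, and define a principal circle bundle over $M\times M$ by
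\[E=Z\cup(Y'\times\T).\]
We give it the section $-1\in\T$ over the diagonal.

Divide $\T$ into half-circles $I_+$ and $I_-$ centred at $1$ and $-1$, and put $E^\circ=Z\cup(Y'\times I_+)$. Then $E^\circ$ is obtained from $Z$ by attaching a $TM$-handle, whose attaching map corresponds to that of $Q$. By Lemma~\ref{HandleLemma} there is a simple map $E^\circ\to P\cup Q$. By Lemma~\ref{BallLemma} there is therefore a simple map $E^\circ\to\Ball(TM\oplus\R)$.

Finally, $E$ is obtained from $E^\circ$ by attaching the $(TM\oplus\R)$-handle $Y'\times I_-$, and the associated collapse map is $c$. Likewise $S^{TM\oplus\R}$ is obtained from $\Ball(TM\oplus\R)$ by attaching a $(TM\oplus\R)$-handle, and the associated collapse map is homotopic to the identity. The two attaching maps correspond up to homotopy, since the fibres of $\Ball(TM\oplus\R)$ are contractible. By Lemma~\ref{HandleLemma} there is a simple map $E\to S^{TM\oplus\R}$ homotopic to $c$. So $c$ is simple.
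\end{proof}

\end{document}
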